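\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ra}{\rightarrow}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\per}{per}

\begin{document}

\title[Prym-Tyurin varieties and correspondences]{Prym-Tyurin varieties and correspondences of small degree}
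\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14H40, 14H30, 14H60}
\keywords{Prym-Tyurin variety, correspondence, Torelli theorem, Picard bundle}

\begin{abstract}
We show that a homomorphism between Jacobians is induced by a unique correspondence of small degree, provided that its Rosati trace is small compared with the gonalities of the curves in all ranks. For curves of large genus with a spectral gap, this describes all abelian subvarieties of a given exponent. Those of exponent 3 are exactly the Prym varieties of triple coverings and their complements.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g$. The {\it exponent} of an abelian subvariety $P \subset JC$ is the exponent of the polarization induced on $P$. If this polarization is $m$ times a principal one, $P$ is called a {\it Prym-Tyurin variety of exponent $m$}. Every principally polarized abelian variety arises in this way for some $m$. Exponent 1 gives the Jacobians. Exponent 2 was classified by Welters \cite{w}. It is accessible because a subvariety of exponent 2 defines an involution of the polarized Jacobian, to which the Torelli theorem applies.

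For $m \geq 3$ there is no such automorphism. Many examples have been constructed from coverings and correspondences (see \cite{k}, \cite{lrr}, \cite{clrr}), and the triple coverings with principally polarized Prym variety were determined in \cite{lo}. Here we study the converse question: does a subvariety of small exponent come from a correspondence of small degree? Jacobi inversion only provides a correspondence of degree at most $g$. We prove a Torelli theorem for arbitrary homomorphisms of Jacobians, which for a large class of curves replaces $g$ by a number depending only on $m$.
\\

Section 2 collects the facts about correspondences which we need. In Section 3 we consider the {\it stable gonality} $\gamma(C)$, the infimum of the slopes of the semistable bundles $E$ on $C$ with $h^0(E) \geq 2\rk E$. It is closely related to the higher Clifford indices of \cite{ln}. We show that $\gamma(C) \geq \lambda_1(g-1)/2$, where $\lambda_1$ is the first eigenvalue of the hyperbolic Laplacian. We also show that $\gamma(C) \geq (g_X-1)/(200n)^2$ for every covering $C$ of degree $n$ of a very general curve $X$ of large genus, whatever its ramification.

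Section 4 contains two lemmas on linear systems. In Section 5 we prove the main result (Theorem \ref{main}). For a homomorphism $u: JY \ra JX$ with transpose $u^\dagger$, let $t(u)$ be the analytic trace of $u^\dagger u$. {\it If
$$
50\, t(u) \leq \gamma(Y) \sqrt{\gon(X)},
$$
then $u$ is induced by a unique correspondence $\sum n_iD_i$ on $X \times Y$ such that}
$$
\sum |n_i| \deg(D_i \ra Y) \leq \frac{2\,t(u)}{\gamma(Y)}.
$$
For curves of genus $g$ with $\lambda_1$ bounded below, the hypothesis allows traces up to a constant times $g^{3/2}$, whereas a polarized isomorphism has trace $g$. For such curves, a homomorphism of bounded norm is therefore induced in large genus by a correspondence of degree bounded independently of $g$.

The proof uses the Picard bundles of $X$. Their restrictions to $X$ and $-X$ were studied in \cite{el}, and we restrict them instead to $u(Y)$ and $-u(Y)$. Multiplication of sections shows that one of the two restrictions is very unstable. The destabilizing subbundle turns out to be defined by a divisor on $X \times Y$, and subtracting this divisor lowers the trace.
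\\

In Section 6 we assume that $50m^2g \leq \gamma(C)\sqrt{\gon(C)}$. This holds if $\lambda_1 \geq 55\,m^{4/3}g^{-1/3}$. For fixed $m$ and $n$ and large genus, it also holds for all coverings of degree $n$ of a very general curve $X$ with $o(g_X^{3/2})$ branch points. We show that the abelian subvarieties of exponent dividing $m$ are in bijection with the symmetric correspondences satisfying $D \circ D = mD$ as divisors. Apart from a multiple of the diagonal, these have degree at most $m^2/4$ (Theorem \ref{thmexp}). For $m=3$ we get a converse to the construction of \cite{lo}: every subvariety of exponent 3 is the Prym variety of a triple covering or its complement (Theorem \ref{thm3}).

The last section deals with isogenies and endomorphism rings. One consequence concerns all curves: if $JC$ has real or complex multiplication by a fixed order other than $\ZZ$, then $\lambda_1 = O(g^{-1/3})$ (Theorem \ref{thmend}).
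\\

We do not classify the Prym-Tyurin varieties of all curves. Our hypothesis fails for curves of small genus or small gonality, for instance for plane curves. The classification in exponent 3 is false without some hypothesis of this kind (Remark \ref{remlrr}).

\section{Correspondences}

All curves are smooth, connected and projective over $\CC$, and of genus at least 2 unless they appear as quotients of other curves. By a {\it correspondence from $Y$ to $X$} we mean a divisor $D = \sum n_iD_i$ on $X \times Y$, where the $D_i$ are distinct irreducible curves, none of which is a fibre of a projection. Let $a_i$ and $b_i$ be the degrees of $D_i$ over $X$ and $Y$ respectively. We define the {\it degree} and the {\it absolute degree} of $D$ by
$$
\deg D = \sum n_ib_i, \qquad d(D) = \sum |n_i|b_i.
$$
For $y \in Y$, the restriction of $D$ to $X \times \{y\}$ is a divisor $D(y)$ of degree $\deg D$ on $X$. This defines a homomorphism $u_D: JY \ra JX$. The transposed correspondence $D^t$ induces the transpose $u_D^\dagger$ with respect to the principal polarizations.

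Correspondences are composed by the rule $(D \circ E)(z) = D(E(z))$. We have $u_{D \circ E} = u_Du_E$ and
$$
\deg (D \circ E) = \deg D \cdot \deg E, \qquad d(D \circ E) \leq d(D)\,d(E).
$$
Evaluating at a general point of $Y$, one sees that
\begin{equation} \label{diagcoef}
\mbox{the coefficient of the diagonal $\Delta$ in } D^t \circ D \mbox{ is } \sum n_i^2b_i.
\end{equation}

\begin{lem} \label{unique}
If $u_D = 0$ and $d(D) < \gon(X)$, then $D=0$.
\end{lem}

\begin{proof}
Write $D = D^+ - D^-$ with $D^\pm$ effective and without common component. For $y,y' \in Y$ the effective divisors $D^+(y) + D^-(y')$ and $D^+(y') + D^-(y)$ are linearly equivalent and of degree $d(D)$. Hence they are equal. For general $y,y'$ the divisor $D^+(y)$ is disjoint from $D^+(y')$ and from $D^-(y)$. So $D^+ = 0$, and likewise $D^- = 0$.
\end{proof}

For a homomorphism $u: JY \ra JX$ we put
$$
t(u) = \tfrac12 \Tr\big(u^\dagger u \,|\, H_1(JY,\QQ)\big).
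$$
This is a positive definite quadratic form with integer values, and $t(u^\dagger) = t(u)$. A line bundle $\cL$ on $X \times Y$ induces a homomorphism $u_\cL: JY \ra JX$, and every homomorphism arises in this way (see \cite[Section 11.5]{bl}).

Suppose that $\cL$ has degree $g_X - 1 + k$ on the curves $X \times \{y\}$ and degree $e$ on the curves $\{x\} \times Y$. The K\"unneth decomposition gives $(\cL^2) = 2(g_X-1+k)e - 2t(u_\cL)$. If $p: X \times Y \ra Y$ denotes the projection, Grothendieck-Riemann-Roch yields
\begin{equation} \label{grr}
\deg p_*\cL - \deg R^1p_*\cL = ke - t(u_\cL).
\end{equation}

\begin{lem} \label{lower}
If $u \neq 0$, then $\gon(Y) \leq 2t(u)$.
\end{lem}

\begin{proof}
The map $Y \ra JX$ defined by $u$ is not constant. By \eqref{grr} with $k=0$, the pull-back of the theta divisor $\Theta$ has degree $t(u)$. The assertion follows, since $|2\Theta|$ has no base points.
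\end{proof}

\section{The stable gonality}

For a curve $C$ of genus $g$ we define
$$
\gamma(C) := \inf \left\{ \mu(E) \;|\; E \mbox{ semistable on } C, \; h^0(E) \geq 2 \rk E \right\},
$$
where $\mu(E) = \deg E / \rk E$. Clifford's theorem for semistable bundles gives the first of the inequalities
$$
1 \leq \gamma(C) \leq \gon(C) \leq g.
$$
This section gives lower bounds for $\gamma(C)$. They show where the main theorem applies, and are not used in its proof.

The next proposition is due to Yang and Yau \cite{yy} in the case of pencils. The use of balanced maps to Grassmannians for higher rank is due to Arezzo, Ghigi and Loi \cite{agl}. Since their stability hypothesis differs from ours, we include the argument.

\begin{prop} \label{yangyau}
Let $dA$ be a smooth non-negative $2$-form on $C$, and $\Omega \subset C$ a measurable set of area $|\Omega| > 0$. Suppose that
$$
\lambda \int_\Omega (\varphi - \overline{\varphi})^2 dA \leq \int_C |d\varphi|^2
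$$
for all smooth real functions $\varphi$, where $\overline{\varphi}$ is the mean of $\varphi$ on $\Omega$ and the right hand side is the Dirichlet integral. Then $\gamma(C) \geq \lambda |\Omega|/8\pi$.
\end{prop}

\begin{proof}
Let $E$ be semistable with $h^0(E) \geq 2 \rk E$. For a non-zero subspace $V \subset H^0(E)$, let $F_V \subset E$ be the subsheaf which it generates. Choose $V$ with $\dim V/\rk F_V$ maximal, and of minimal dimension with this property. Put $F = F_V$, $n = \dim V$ and $r = \rk F$. Then $n \geq 2r$, $\mu(F) \leq \mu(E)$ and
\begin{equation} \label{stab}
\rk F_{V'} \geq \frac{r \dim V' + 1}{n} \quad \mbox{for} \quad 0 \neq V' \subsetneq V.
\end{equation}
Fix hermitian metrics on $V$ and $F$, and let $e_x: V \ra F_x$ be the evaluation. For a positive hermitian endomorphism $H$ of $V$ with $\det H = 1$ put
$$
\Phi(H) = \int_\Omega \log \det (e_xHe_x^*)\, dA.
$$

We claim that $\Phi$ attains its minimum. Let $v_1, \dots, v_n$ be an orthonormal basis of $V$, and let $I$ be the set of indices $j$ at which the rank of the sheaf generated by $v_1, \dots, v_j$ jumps. Then $v_I = \bigwedge_{i \in I} v_i$ is a non-zero section of $\det F$. If $\ell_1 \geq \dots \geq \ell_n$ and $\sum \ell_i = 0$, then \eqref{stab} gives
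$$
\sum_{i \in I} \ell_i = \sum_{j<n} \Big( \#(I \cap [1,j]) - \frac{jr}{n} \Big)(\ell_j - \ell_{j+1}) \geq \frac{\ell_1 - \ell_n}{n}.
$$
Suppose that $H$ has eigenvalues $\exp(\ell_i)$ in an orthonormal basis $(v_i')$ close to $(v_i)$. The Cauchy-Binet formula gives
$$
\Phi(H) \geq \frac{|\Omega|}{n}(\ell_1 - \ell_n) + \int_\Omega \log |v'_I|^2 dA,
$$
and the last integral is bounded below for $(v_i')$ near $(v_i)$. The claim follows, since the set of orthonormal bases is compact.

Changing the metric of $V$, we may assume that the minimum is attained at $H = 1$. The vanishing of the derivative means that the orthogonal projection $\Pi_x = e_x^*(e_xe_x^*)^{-1}e_x$ has mean $r/n$ on $\Omega$. In the Hilbert-Schmidt norm we have $\|\Pi_x - r/n\|^2 = r(1-r/n) \geq r/2$. On the other hand $\int_C \|d\Pi\|^2 = 4\pi \deg F$, since $x \mapsto \Ker e_x$ is a holomorphic map of degree $\deg F$ to a Grassmannian. Applying the hypothesis to the coordinates of $\Pi$, we get $\lambda|\Omega|\,r/2 \leq 4\pi \deg F$.
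\end{proof}

Taking $\Omega = C$ with the hyperbolic metric, we obtain

\begin{cor} \label{gap}
$\gamma(C) \geq \lambda_1(C)(g-1)/2$.
\end{cor}

A covering of a curve with large $\lambda_1$ may have small $\lambda_1$. Its stable gonality is nevertheless large. Recall that the {\it Cheeger constant} of a hyperbolic surface is the infimum of $\per(\Omega)/|\Omega|$ over the subsets $\Omega$ of at most half the total area, where $\per$ denotes the perimeter.

\begin{prop} \label{cheeger}
Let $f: C \ra X$ be a covering of degree $n$ of a curve of genus $g_X \geq 2$ with Cheeger constant $h$. Then
$$
\gamma(C) \geq \frac{h^2(g_X-1)}{400\,n^2}.
$$
\end{prop}

\begin{proof}
We give $C$ the pull-back of the hyperbolic metric of $X$, and put $A = 4\pi(g_X-1)$. We use the standard compactness, slicing and coarea theorems for sets of finite perimeter (see \cite{ma}).

If $\Omega \subset C$ has area at most $A/2$, then $\per(\Omega) \geq h|\Omega|$. In fact, the function $x \mapsto \#(f^{-1}(x) \cap \Omega)$ has integral $|\Omega|$, total variation at most $\per(\Omega)$, and is non-zero on a set of area at most $A/2$. So it suffices to apply the definition of $h$ to its superlevel sets.

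Put $\epsilon = h/5n$, and let $\Omega$ minimize $\per(\Omega) + \epsilon|\Omega|$ among the sets of area at least $A/4$. Comparing with $C$ itself, we see that the minimum is at most $hA/5$. By the previous remark this forces $|\Omega| > A/2$.

Let $\varphi$ be a smooth function with median 0 on $\Omega$. For $s>0$ the set $\Omega \cap \{\varphi \leq s\}$ has area at least $A/4$. So the minimality of $\Omega$ gives
$$
\mbox{length}(\Omega \cap \{\varphi = s\}) \geq \epsilon\, |\Omega \cap \{\varphi > s\}|
$$
for almost all $s > 0$, and the same holds for $-\varphi$. The coarea formula implies $\int_\Omega 2|\varphi||d\varphi|\,dA \geq \epsilon \int_\Omega \varphi^2 dA$. By the Cauchy-Schwarz inequality, Proposition \ref{yangyau} applies with $\lambda = \epsilon^2/4$. This gives $\gamma(C) \geq \epsilon^2A/64\pi$, as asserted.
\end{proof}

\begin{cor} \label{general}
If $X$ is a very general curve of sufficiently large genus, then every covering $C \ra X$, of any degree $n$, satisfies $\gamma(C) \geq (g_X-1)/(200n)^2$.
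\end{cor}

\begin{proof}
Mirzakhani showed that, for any constant $c < \log 2/(\pi + \log 2)$, the Weil-Petersson probability of $h \geq c$ tends to 1 with the genus \cite[Theorem 4.8]{mi}. So in large genus the curves with $h \geq 1/10$ form a set of positive measure in $\cM_{g_X}$. This set contains a point lying on no proper subvariety defined over $\QQ$. Any two such points are conjugate under an automorphism of $\CC$, and $\gamma$ is invariant under conjugation. Now apply Proposition \ref{cheeger}.
\end{proof}

\section{Families of linear systems}

In this section $X$ is a curve of genus $g$. We write $\Pic_k = \Pic^{g-1+k}(X)$ for the variety of line bundles of Euler characteristic $k$.

\subsection{Base divisors}

Let $0 \leq q < k$. A {\it family of linear systems of codimension $q$} on $\Pic_k$ consists of a dense open set $U \subset \Pic_k$ of non-special line bundles and subspaces $V_L \subset H^0(L)$ of codimension $q$, for $L \in U$, which are the fibres of a subbundle of the Picard bundle over $U$.

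\begin{lem} \label{base}
Suppose we are given families of linear systems of codimension $q$ on $U \subset \Pic_k$ and of codimension $q'$ on $U' \subset \Pic_{k+1}$. Suppose that $V_L \subset V_{L(x)}$ whenever $L \in U$ and $L(x) \in U'$. Then

\emph{(a)} $q' \leq q$;

\emph{(b)} if $q' = q$, there is a unique effective divisor $B$ of degree $q$ such that $V_L \subset H^0(L(-B))$ for all $L \in U$.
\end{lem}

\begin{proof}
Let $Z \subset X^{(g+k-1)}$ and $Z' \subset X^{(g+k)}$ be the closures of the sets of divisors belonging to the two families. They are irreducible, of dimensions $g+k-q-1$ and $g+k-q'$. By hypothesis $Z + X \subset Z'$. Since the addition of divisors is a finite map, this gives (a).

Suppose now $q' = q$, so that $Z' = Z + X$. After shrinking $U'$, the base divisor $B_L$ of $V_L$ has constant degree and depends algebraically on $L \in U'$. Let $Z^0 \subset Z'$ be the set of divisors $B_L + E$ of the family for which $E$ is reduced and disjoint from $B_L$. It is open, and dense by Bertini's theorem. Since $\dim V_L = k+1-q \geq 2$, the degree $n$ of $E$ is positive. Consider
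$$
I := \{ (B_L + E, x) \in Z^0 \times X \;|\; x \in E \}.
$$
This is an open subset of a projective bundle over $\{(L,x) \,|\, x \notin B_L\}$. So $I$ is irreducible, of the same dimension as $Z'$.

If $(F,x) \in Z \times X$ is general, then $F+x \in Z^0$, and $(\cO(F+x),x)$ is a general point of $\Pic_{k+1} \times X$. Hence $(F+x,x) \in I$. For dimension reasons these pairs are dense in $I$. Therefore $G - x \in Z$ for all $(G,x) \in I$, which implies
\begin{equation} \label{move}
G - x + X \subset Z' \quad \mbox{for all} \quad (G,x) \in I.
\end{equation}

Fix $G = B + x_1 + \dots + x_n \in Z^0$, where $B$ is the base divisor. Consider the irreducible varieties
$$
S_i = B + X^{(i)} + x_{i+1} + \dots + x_n,
$$
all of which contain $G$. Suppose that $S_i \subset Z'$ for some $i<n$. The condition $(G',x_{i+1}) \in I$ is open in $G' \in S_i$ and holds for $G' = G$. So \eqref{move} gives $S_{i+1} \subset Z'$. By induction, $B + X^{(n)} \subset Z'$.

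For general $E \in X^{(n)}$ the divisor $B+E$ lies in $Z^0$ and the corresponding base divisor is disjoint from $E$, because these are open conditions which hold for $G$. This base divisor has the same degree as $B$, so it equals $B$. Hence $h^0(E) \geq k+1-q \geq 2$. Since $E$ is a general effective divisor, it follows that $h^0(E) = n-g+1$. Thus $n \geq g+k-q = \dim Z'$. We conclude that $Z' = B + X^{(n)}$ and $\deg B = q$. From $Z + X = Z'$ we see that every divisor of $Z$ contains $B$.

For the uniqueness, note that for an effective divisor $B'$ of degree greater than $q$ we have $h^0(L(-B')) < k-q$ for general $L \in \Pic_k$.
\end{proof}

\subsection{Products of sections}

\begin{lem} \label{product}
Let $Y \ra \Pic^0(X)$, $y \mapsto \alpha_y$, be a non-constant morphism from a curve. Let $k \geq 1$ and suppose that $\gon(X) > 12k^2$. Then for general $N,N' \in \Pic_k$ the subspaces
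$$
H^0(N \otimes \alpha_y) \cdot H^0(N' \otimes \alpha_y^{-1}) \subset H^0(N \otimes N'), \qquad y \in Y,
$$
span a space of dimension at least $2k^2$.
\end{lem}

\begin{proof}
Put $b = 6k^2$. For $L \in \Pic^b(X)$ and either sign, the set of $y \in Y$ with $h^0(L \otimes \alpha_y^{\pm 1}) > 0$ is closed. These sets form algebraic families, so there is an integer $c \geq 1$ such that each of them either equals $Y$ or has at most $c$ elements. Choose $n > 2kc$ distinct points $y_i \in Y$ and write $\alpha_i = \alpha_{y_i}$.

Suppose the lemma is false. Then for general $N,N'$ the subspaces belonging to $y_1, \dots, y_n$ span a space of dimension less than $2k^2$. We claim that
\begin{equation} \label{effective}
\mbox{there is an } L \in \Pic^b(X) \mbox{ with } h^0(L \otimes \alpha_y^{-1}) > 0 \mbox{ for all } y \in Y.
\end{equation}

Fix a general $N'$ and consider the evaluation map
$$
W := \bigoplus_{i=1}^n \alpha_i \otimes H^0(N' \otimes \alpha_i^{-1}) \longrightarrow N'.
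$$
Let $F$ be its kernel and $w = \rk W$. For $j \geq 0$ and general $N \in \Pic_j$ put $h(j) = h^0(F \otimes N)$. Then
$$
\sigma(j) := jw - h(j)
$$
is the rank of $H^0(W \otimes N) \ra H^0(N' \otimes N)$. So $\sigma(0) = 0$ and $\sigma(k) < 2k^2$.

Let $G_N \subset F$ be the smallest subbundle with $H^0(G_N \otimes N) = H^0(F \otimes N)$, and let $\rho(j)$ be its rank for general $N \in \Pic_j$. Evaluation at a general point shows that $h(j) - h(j-1) = \rho(j)$. Moreover $G_N \subset G_{N(x)}$. Hence
$$
r(j) := w - \rho(j) = \sigma(j) - \sigma(j-1)
$$
is a non-increasing sequence of positive integers. In particular $\sigma$ is concave and $r(k) \leq \sigma(k)/k < 2k$. So there is a $j$ with $k \leq j < 3k$ and $r(j) = r(j+1)$.

For this $j$ we have $G_N = G_{N(x)} = G_{N(x-x')}$ for general $N \in \Pic_j$ and general $x,x' \in X$. Repeating this $g$ times, we see that $G_N$ is a fixed subbundle $G$ for general $N \in \Pic_j$. Then $G \otimes N$ is generically generated for general $N \in \Pic_i$ and all $i \geq j$. So from $i=j$ on, the generic value of $h^0(G \otimes N)$ grows by $\rk G$ at each step, and so does $\chi(G \otimes N)$. The two agree for large $i$, hence for $i = j$. This means that $h(j) = \deg G + j\rho(j)$. Since $\deg W = 0$, the bundle $\overline{W} = W/G$ satisfies
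$$
\rk \overline{W} = r(j) < 2k, \qquad \deg \overline{W} = \sigma(j) - jr(j) \leq \frac{j}{k}\sigma(k) < b.
$$

Write $W$ as a direct sum of copies of the $\alpha_i$. Each summand has non-zero image in $\overline{W}$, since $W \ra N'$ factors via $\overline{W}$. Choose summands $\beta_1, \dots, \beta_r$, with $r = r(j)$, which give a basis of the generic fibre of $\overline{W}$. Each $\alpha_i$ can replace some $\beta_l$ in this basis. Taking determinants, we get
$$
h^0(L_l \otimes \alpha_i^{-1}) > 0, \qquad \mbox{where} \quad L_l = \det \overline{W} \otimes \bigotimes_{l' \neq l} \beta_{l'}^{-1}.
$$
Since $n > rc$, some index $l$ occurs for more than $c$ values of $i$. Adding an effective divisor to $L_l$ so as to reach degree $b$, we obtain \eqref{effective}.

Exchanging the roles of $N$ and $N'$, we also find an $L' \in \Pic^b(X)$ with $h^0(L' \otimes \alpha_y) > 0$ for all $y$. Choose $E_y \in |L \otimes \alpha_y^{-1}|$ and $E_y' \in |L' \otimes \alpha_y|$. All the divisors $E_y + E_y'$ belong to $|L \otimes L'|$, and there are infinitely many of them, because $\alpha$ is not constant. Hence $\gon(X) \leq 2b = 12k^2$, a contradiction.
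\end{proof}

\section{The Torelli theorem for homomorphisms}

\subsection{The set up}

Let $u: JY \ra JX$ be a non-zero homomorphism, and write $t = t(u)$ and $\gamma = \gamma(Y)$. Choose a line bundle $\cU$ on $X \times Y$ which induces $u$ and has degree 0 on the fibres of both projections. Let $\alpha_y$ be its restriction to $X \times \{y\}$. We denote line bundles on $X$ and their pull-backs to $X \times Y$ by the same letter.

For $k \geq 1$ the special line bundles have codimension at least 2 in $\Pic_k$. So for general $N \in \Pic_k$ we have $h^1(N \otimes \alpha_y^{\pm 1}) = 0$ for all $y \in Y$. Then
$$
M_N := p_*(\cU \otimes N) \qquad \mbox{and} \qquad M_N' := p_*(\cU^{-1} \otimes N)
$$
are vector bundles of rank $k$ on $Y$. According to \eqref{grr} they have degree $-t$. Evaluation at $k$ general points of $X$ embeds each of them, as a sheaf, in a direct sum of line bundles of degree 0. In particular all their subsheaves have degree at most 0.

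\subsection{Lowering the trace}

\begin{prop} \label{peel}
Let $\kappa$ be an integer with $\kappa \geq 2t/\gamma$ and $108\kappa^2 < \gon(X)$. Then there is a correspondence $D$ from $Y$ to $X$ such that $t(u - u_D) < t$ and
$$
t(u - u_D) \leq t - \frac{\gamma}{2}\,d(D) - \kappa\, d(D^t).
$$
\end{prop}

\begin{proof}
We show first that one of the two Picard bundles is very unstable. Let $N,N' \in \Pic_{3\kappa}$ be general. Multiplication of sections defines a map of vector bundles on $Y$,
$$
M_N \otimes M'_{N'} \longrightarrow H^0(X,N \otimes N') \otimes \cO_Y.
$$
By Lemma \ref{product} the images of its fibres span a space of dimension at least $2(3\kappa)^2$. Dualizing, we see that $A = (M_N \otimes M'_{N'})^\vee$ satisfies $h^0(A) \geq 2 \rk A$. The same inequality then holds for one of the Harder-Narasimhan factors of $A$. So $\mu_{\max}(A) \geq \gamma$ by the definition of $\gamma$. Since tensor products of semistable bundles are semistable, this says that
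$$
\mu_{\min}(M_N) + \mu_{\min}(M'_{N'}) \leq -\gamma.
$$
The assertion does not change if we replace $u$ and $D$ by $-u$ and $-D$. So we may assume that
\begin{equation} \label{unstable}
\mu_{\min}(M_N) \leq -\gamma/2 \quad \mbox{for general } N \in \Pic_{3\kappa}.
\end{equation}

For $2\kappa \leq k \leq 3\kappa$ and general $N \in \Pic_k$, let $V_N \subset M_N$ be the part of the Harder-Narasimhan filtration with slopes greater than $-\gamma/2$. Over a dense open set $U_k \subset \Pic_k$ the $V_N$ form an algebraic family of subbundles (see \cite[Theorem 2.3.2]{hl}). Let $q(k)$ be the rank of $M_N/V_N$. We have
\begin{equation} \label{degV}
0 \geq \deg V_N \geq -t + q(k)\,\gamma/2.
\end{equation}
In particular $q(k) \leq \kappa < k$. Comparing slopes, we see that the inclusion $M_N \subset M_{N(x)}$ maps $V_N$ into $V_{N(x)}$. Hence, for every $y \in Y$, the fibres
$$
V_{N,y} \subset H^0(N \otimes \alpha_y)
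$$
are families of linear systems to which Lemma \ref{base} applies. Part (a) of the lemma and \eqref{unstable} give
$$
\kappa \geq q(2\kappa) \geq q(2\kappa+1) \geq \dots \geq q(3\kappa) \geq 1.
$$
So there is a $k \geq 2\kappa$ with $q(k) = q(k+1) =: q$.

By part (b), for every $y$ there is a unique effective divisor $B_y$ of degree $q$ such that $V_{N,y} \subset H^0(N \otimes \alpha_y(-B_y))$ for all $N \in U_k$. This condition defines a closed subset of $Y \times X^{(q)}$ which maps bijectively onto $Y$. So $y \mapsto B_y$ is a morphism, and the $B_y$ are the fibres of an effective divisor $B$ on $X \times Y$. Let $D$ be the correspondence obtained from $B$ by removing the components of the form $\{x\} \times Y$. Then $d(D) \leq q$, and $B$ has degree $d(D^t)$ on the curves $\{x\} \times Y$.

Since $k - q \geq 1$, for general $N \in U_k$ the line bundles $N \otimes \alpha_y(-B_y)$ are non-special for all $y$. Hence the line bundle $\cL = \cU \otimes N(-B)$ has $R^1p_*\cL = 0$, and $p_*\cL$ is a subbundle of $M_N$ with the same fibres as $V_N$. Since $\cL$ induces $u - u_D$, formula \eqref{grr} gives
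$$
\deg V_N = -(k-q)\,d(D^t) - t(u-u_D).
$$
Together with \eqref{degV} we get
$$
t(u-u_D) \leq t - q\gamma/2 - (k-q)\,d(D^t).
$$
This implies the assertion, because $q \geq 1$, $q \geq d(D)$ and $k - q \geq \kappa$.
\end{proof}

\subsection{The main theorem}

\begin{thm} \label{main}
Let $u: JY \ra JX$ be a homomorphism with
$$
50\,t(u) \leq \gamma(Y)\sqrt{\gon(X)}.
$$
Then there is a unique correspondence $D$ from $Y$ to $X$ with $u_D = u$ and
$$
d(D) \leq \frac{2\,t(u)}{\gamma(Y)}.
$$
Moreover $d(D^t) < \gamma(Y)/2$.
\end{thm}

\begin{proof}
We may assume $u \neq 0$. Put $\delta = \gon(X)$. Lemma \ref{lower} and the hypothesis give
$$
1 \leq 2t/\gamma \leq \sqrt{\delta}/25.
$$
So the uniqueness follows from Lemma \ref{unique}.

The integer $\kappa = \lfloor \sqrt{\delta}/11 \rfloor$ satisfies $\kappa \geq \sqrt{\delta}/22 \geq 2t/\gamma$ and $108\kappa^2 < \delta$. Hence Proposition \ref{peel} applies, with this $\kappa$, to every non-zero homomorphism of trace at most $t$. We apply it repeatedly. The trace is a non-negative integer and decreases at each step, so we arrive at the zero homomorphism. The sum $D$ of the correspondences obtained on the way satisfies $u_D = u$ and
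$$
\frac{\gamma}{2}\,d(D) + \kappa\,d(D^t) \leq t.
$$
This gives the bound for $d(D)$, as well as $d(D^t) \leq 22t/\sqrt{\delta} < \gamma/2$.
\end{proof}

For the applications a symmetric form is more convenient. Put
$$
\delta = \min\{\gon(X),\gon(Y)\}, \qquad \beta(X,Y) = \frac{1}{50}\min\{\gamma(X),\gamma(Y)\}\sqrt{\delta},
$$
and $\beta(C) = \beta(C,C)$. If $t(u) \leq \beta(X,Y)$, the theorem applies to both $u$ and $u^\dagger$. We denote the correspondence attached to $u$ by $D_u$.

\begin{cor} \label{symmetric}
If $t(u) \leq \beta(X,Y)$, then $d(D_u) \leq \sqrt{\delta}/25$ and $D_{u^\dagger} = D_u^t$.
\end{cor}

\begin{proof}
The inequality is immediate. The correspondence $D_u^t - D_{u^\dagger}$ from $X$ to $Y$ induces the zero homomorphism. Its absolute degree is at most $\gamma(Y)/2 + \sqrt{\delta}/25 < \gon(Y)$, so it vanishes by Lemma \ref{unique}.
\end{proof}

\begin{rem} \label{range}
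We have $\beta(C) \geq \gamma(C)^{3/2}/50$. So Corollary \ref{gap} shows that $m^2g \leq \beta(C)$ as soon as $\lambda_1(C) \geq 55\,m^{4/3}g^{-1/3}$. By Corollary \ref{general}, a covering $C$ of degree $n$ of a very general curve $X$ of large genus has
$$
\beta(C) \geq \frac{(g_X-1)^{3/2}}{4 \cdot 10^8\, n^3}.
$$
\end{rem}

\section{Abelian subvarieties of small exponent}

Let $C$ be a curve of genus $g$ and gonality $\delta$. The abelian subvarieties $P \subset JC$ correspond bijectively to the symmetric idempotents $\varepsilon_P \in \End_\QQ(JC)$. The exponent of $P$ is the least positive integer $e$ with $e\,\varepsilon_P \in \End(JC)$, and $1-\varepsilon_P$ corresponds to the complementary subvariety (see \cite[Sections 5.3 and 12.1]{bl}).

\begin{thm} \label{thmexp}
Let $m \geq 1$ and suppose that $m^2g \leq \beta(C)$.

\emph{(a)} The map $D \mapsto \Ima u_D$ is a bijection between the correspondences on $C$ with
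\begin{equation} \label{quad}
D^t = D, \qquad D \circ D = mD,
\end{equation}
and the abelian subvarieties of $JC$ of exponent dividing $m$.

\emph{(b)} Write a solution of \eqref{quad} as $D = a\Delta + S$, where $S = \sum n_iD_i$ does not contain the diagonal. Then $0 \leq a \leq m$ and
$$
d(S) \leq \sum n_i^2b_i = a(m-a) \leq m^2/4.
$$
\end{thm}

\begin{proof}
Comparing the coefficients of $\Delta$ in \eqref{quad} by means of \eqref{diagcoef}, we get $a^2 + \sum n_i^2b_i = ma$. This proves (b), and shows that $d(D) \leq m^2$.

For (a), note that $m^2 \leq \sqrt{\delta}/50$, since $\gamma(C) \leq g$. If $D$ satisfies \eqref{quad}, then $u_D/m$ is a symmetric idempotent. So $\Ima u_D$ has exponent dividing $m$ and determines $u_D$. It also determines $D$, by Lemma \ref{unique} and the inequality $2m^2 < \delta$.

Conversely, let $P$ be of exponent dividing $m$ and put $u = m\varepsilon_P$. Then $t(u) = m^2 \dim P \leq \beta(C)$. By Corollary \ref{symmetric} the correspondence $D = D_u$ is symmetric and
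$$
d(D \circ D - mD) \leq \frac{\delta}{625} + \frac{m\sqrt{\delta}}{25} < \delta.
$$
Since $u^2 = mu$, Lemma \ref{unique} gives \eqref{quad}.
\end{proof}

A covering $f: C \ra X$ of degree $m$ defines a solution of \eqref{quad} with $a=1$, namely $y \mapsto f^*f(y)$. It induces the endomorphism $f^* \Nm_f$.

\begin{lem} \label{cover}
If $m$ is odd, every solution of \eqref{quad} with $a = 1$ comes from a covering of degree $m$.
\end{lem}

\begin{proof}
We give the group of divisors on $C$ the scalar product for which the points are orthonormal. Let $D(x,y)$ be the coefficient of $x$ in $D(y)$. Let $y$ be general and let $x$ be in the support of $D(y)$, so that $x$ is general as well. Then \eqref{quad} gives
$$
\langle D(x),D(y) \rangle = mD(x,y), \qquad \langle D(x),D(x) \rangle = \langle D(y),D(y) \rangle = m.
$$
Since $D(x,y)$ is a non-zero integer, the Cauchy-Schwarz inequality implies $D(x,y) = \pm 1$ and $D(x) = D(x,y)D(y)$. In particular $D(y)$ has exactly $m$ non-zero coefficients, all equal to $\pm 1$. So $\deg D$ is odd, and hence non-zero. As $D(x)$ and $D(y)$ have the same degree, we conclude that $D(x,y) = 1$.

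Thus $D$ is effective, $D(y)$ is a sum of $m$ distinct points including $y$, and $D(x) = D(y)$ for each of these points $x$. Hence the general fibres of the morphism $C \ra C^{(m)}$, $y \mapsto D(y)$, are the divisors $D(y)$. We take for $X$ the normalization of its image.
\end{proof}

Recall that the Prym variety $P(f)$ of a covering $f: C \ra X$ is the complement of $f^*JX$ in $JC$.

\begin{thm} \label{thm3}
Suppose that $9g \leq \beta(C)$.

\emph{(a)} The abelian subvarieties of exponent $3$ of $JC$ are exactly the varieties $f^*JX$ and $P(f)$, where $f: C \ra X$ is a triple covering.

\emph{(b)} The Prym-Tyurin varieties of exponent $3$ in $JC$ are exactly the Jacobians $f^*JX \simeq JX$, where $f$ is a triple covering which is ramified or non-cyclic.
\end{thm}

\begin{proof}
The hypothesis implies $g \geq \delta \geq 450^2$.

(a): Let $P$ be of exponent 3 and let $D = a\Delta + S$ be the corresponding solution of \eqref{quad}. If $a = 0$ or $3$, then $S = 0$ and $P$ has exponent 1, which is not the case. If $a=1$, then $P = f^*JX$ by Lemma \ref{cover}. If $a = 2$, the lemma applies to $3\Delta - D$ and gives $P = P(f)$.

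Conversely, let $f$ be a triple covering. The exponents of $f^*JX$ and $P(f)$ divide 3. Both varieties are non-zero, since $\delta > 3$. So neither has exponent 1, because the principal polarization of $JC$ is indecomposable.

(b): The pull-back of the polarization of $JC$ under $f^*$ is three times that of $JX$ (see \cite[Section 12.3]{bl}). So $f^*JX$ is of type $(3, \dots, 3)$ if and only if $f^*$ is injective. This fails precisely when $f$ is cyclic and \'etale.

The kernel of the polarization of $P(f)$ is $P(f) \cap f^*JX$, which consists of 3-division points of $f^*JX$. If $P(f)$ were of type $(3, \dots, 3)$, we would get $g - g_X \leq g_X$. With the Hurwitz inequality $g \geq 3g_X - 2$ this gives $g \leq 4$, a contradiction.
\end{proof}

\begin{rem} \label{remlrr}
Some hypothesis is necessary in Theorem \ref{thm3}. In genus 4 there are the principally polarized Prym varieties of \cite{lo}. In arbitrarily large genus there are the Prym-Tyurin varieties of exponent 3 constructed in \cite{lrr}, which are products of two trigonal Jacobians and belong to curves of bounded gonality.
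\end{rem}

\section{Isogenies and endomorphism rings}

The degree of a correspondence is additive and multiplicative. So the possibility of lifting relations between homomorphisms to correspondences imposes arithmetic restrictions.

\begin{thm} \label{thmiso}
Let $X$ and $Y$ be curves of genus $g$, and let $u: JY \ra JX$ be an isogeny with $u^\dagger u = \ell$. Suppose that $\ell g \leq \beta(X,Y)$. Then

\emph{(a)} the correspondence $D_u = \sum n_iD_i$ satisfies $D_u^t \circ D_u = \ell\Delta$ and
$$
\sum n_i^2a_i = \sum n_i^2b_i = \ell;
$$

\emph{(b)} $\ell$ is not a prime number.
\end{thm}

For $\ell = 1$, part (a) says that $\pm D_u$ is the graph of an isomorphism. This is the classical Torelli theorem for these curves, which we have not used.

\begin{proof}
We have $t(u) = \ell g$ and $\ell \leq \sqrt{\delta}/50$. By Corollary \ref{symmetric} the correspondence $D_u^t \circ D_u - \ell\Delta$ has absolute degree at most $\delta/625 + \ell < \delta$. So it vanishes by Lemma \ref{unique}. The same holds for $D_u \circ D_u^t - \ell\Delta$, and (a) follows from \eqref{diagcoef}.

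Taking degrees, we get $(\sum n_ia_i)(\sum n_ib_i) = \ell$. If $\ell$ were prime, one of the two factors would be $\pm\ell$. By (a), the $n_i$ would then be all equal to $1$ or all equal to $-1$. But then both factors would be $\pm\ell$, which is impossible.
\end{proof}

Let $R$ be a ring with an involution $\theta \mapsto \theta^*$, free of finite rank over $\ZZ$. We say that $JC$ has {\it multiplication by $R$} if there is a homomorphism of unital rings $R \ra \End(JC)$ which takes $*$ to the Rosati involution.

\begin{thm} \label{thmend}
Suppose that there is no ring homomorphism $R \ra \ZZ$. Then there is a constant $c$, depending only on $R$, such that every curve $C$ of genus $g \geq 2$ whose Jacobian has multiplication by $R$ satisfies
$$
\gamma(C)\sqrt{\gon(C)} \leq c\,g \qquad \mbox{and} \qquad \lambda_1(C) \leq c\,g^{-1/3}.
$$
\end{thm}

This applies to every order with involution in a simple $\QQ$-algebra other than $\QQ$. In particular it covers real, complex and quaternionic multiplication.

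\begin{proof}
Let $\theta_1 = 1, \theta_2, \dots, \theta_n$ be a basis of $R$, with $\theta_i\theta_j = \sum_l c_{ij}^l\theta_l$. For each $i$ fix a monic polynomial annihilating $\theta_i^*\theta_i$. Let $M \geq 1$ be an upper bound for the absolute values of the roots of these polynomials and for the sums $\sum_l |c_{ij}^l|$. Then $t(\theta_i) \leq Mg$.

Suppose that $\beta(C) \geq Mg$. Then $\sqrt{\delta} \geq 50M$, and the correspondences $E_i = D_{\theta_i}$ are defined. By Corollary \ref{symmetric},
$$
d\Big(E_i \circ E_j - \sum_l c_{ij}^lE_l\Big) \leq \frac{\delta}{625} + \frac{M\sqrt{\delta}}{25} < \delta.
$$
Lemma \ref{unique} shows that $E_1 = \Delta$ and that the $E_i$ satisfy the multiplication table of $R$. So $\theta_i \mapsto \deg E_i$ defines a ring homomorphism $R \ra \ZZ$, contrary to the assumption.

Hence $\gamma(C)\sqrt{\gon(C)} < 50Mg$. In particular $\gamma(C) < (50Mg)^{2/3}$, and the bound for $\lambda_1(C)$ follows from Corollary \ref{gap}.
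\end{proof}

\end{document}
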